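\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}[lemma]{Assumption}

\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{ga-tp}}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\Lw}{L_{\omega_1,\omega}}
\newcommand{\FF}{\mathbb{F}_2}

\begin{document}

\title{Categoricity without Arbitrarily Large Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC:\\
{\bf Main Theorem:} {\em For each $n\geq 1$ there is a complete sentence of $\Lw$ which is categorical in $\aleph_0,\dots,\aleph_n$ and has no model of cardinality $\aleph_{n+2}$. In every infinite cardinal below $\aleph_n$ its class of models has disjoint amalgamation, is Galois-stable, has no long splitting chains and has unique limit models. Amalgamation fails in $\aleph_n$.}

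In particular, an $\aleph_1$-categorical sentence need not have a model of cardinality $\aleph_3$. Thus Shelah's existence theorems from \cite{Sh48}, \cite{Sh87} and \cite{Sh88} are best possible, and the local superstability studied by Grossberg, VanDieren and Villaveces in \cite{GVV} yields neither large models nor amalgamation in the next cardinal. We also show that for each $n$ the Hanf number of the sentences categorical in $\aleph_0,\dots,\aleph_n$ is exactly $\beth_{\omega_1}$.
\end{abstract}

\maketitle

\section{Introduction}

Our context is that of abstract elementary classes (AECs), and our examples are of the most classical kind: each is the class of models of one complete sentence of $\Lw$, ordered by $L_{\infty,\omega}$-elementary submodel. We ask how many larger models such a class must have if it is categorical and superstable in its first few cardinals. For background on AECs and Galois types see \cite{Ba} or \cite{Shi}.

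Without compactness, the existence of large models has to be either assumed or derived from a structure theory. Grossberg, VanDieren and Villaveces \cite{GVV} isolated hypotheses on the models of a single cardinality $\mu$ which play the part of superstability. They used them, inside a monster model, to study the uniqueness of limit models. We recall the notions involved. As usual, $\K_\mu$ is the class of models in $\K$ of cardinality $\mu$.

\begin{definition}
Let $\K$ be an AEC and $\mu\geq\LS(\K)$. All models below are in $\K_\mu$.
\begin{enumerate}
\item An extension $N$ of $M$ is \emph{universal over $M$} if every extension of $M$ embeds into $N$ over $M$.
\item A \emph{$(\mu,\sigma)$-limit model over $M$} is the union of a continuous chain $\langle M_i\mid i<\sigma\rangle$, with $\sigma<\mu^+$ a limit ordinal, in which $M_0=M$ and each $M_{i+1}$ is a proper universal extension of $M_i$.
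\item A Galois type $p$ over $M$ \emph{$\mu$-splits} over $M_0\prec_{\K}M$ if there are models $N_1,N_2$ between $M_0$ and $M$ and an isomorphism $h:N_1\to N_2$ over $M_0$ with $h(p\rest N_1)\neq p\rest N_2$.
\item $\K$ has \emph{no long splitting chains} in $\mu$ if every type over the union of a chain in $\K_\mu$, of limit length less than $\mu^+$, does not $\mu$-split over some member of the chain.
\end{enumerate}
\end{definition}

Usually (4) is required only for chains of universal extensions. Our examples satisfy it for all chains.

Local hypotheses of this kind do produce larger models. A good $\mu$-frame gives a model of cardinality $\mu^{++}$ \cite[II.4.13]{Shi}, and Mazari-Armida, Vasey and Yang \cite{MVY} reach the same conclusion from amalgamation, no maximal models, stability and continuity of splitting in $\mu$. These results descend from the following theorems of Shelah, the first of which answered a question of Baldwin.

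\begin{fact}\label{shelah}
Let $\varphi$ be a sentence of $\Lw$.
\begin{enumerate}
\item \textup{(\cite{Sh48}; in ZFC, \cite{Sh88})} If $\varphi$ is categorical in $\aleph_1$, then it has a model of cardinality $\aleph_2$.
\item \textup{(\cite{Sh87})} Assume $2^{\aleph_m}<2^{\aleph_{m+1}}$ for all $m<\omega$. If $\varphi$ is categorical in $\aleph_1,\dots,\aleph_n$, then it has a model of cardinality $\aleph_{n+1}$. If this holds for every $n$, then $\varphi$ has arbitrarily large models and is categorical in every uncountable cardinal.
\end{enumerate}
\end{fact}

Hart and Shelah \cite{HaSh} showed that finitely many cardinals do not suffice for the transfer of \emph{categoricity} in (2). Their sentences, however, have models of every infinite cardinality, and they even have disjoint amalgamation \cite{BaKo}. So they leave the transfer of \emph{existence} untouched.

\begin{question}[Existence problem]\label{question}
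Must an $\aleph_1$-categorical sentence of $\Lw$ have arbitrarily large models, or at least a model of cardinality $\aleph_3$? Does it help to assume categoricity, superstability and the uniqueness of limit models in finitely many consecutive cardinals?
\end{question}

We answer Question \ref{question} negatively. The models can stop at the first cardinal that Fact \ref{shelah} allows.

\begin{theorem}[Main Theorem]\label{main}
Let $1\leq n<\omega$. There is a complete sentence of $\Lw$ whose class $\K$ of models has the following properties.
\begin{enumerate}
\item $\K$ is categorical in $\aleph_0,\dots,\aleph_n$.
\item In each infinite $\mu<\aleph_n$, the class $\K$ has disjoint amalgamation and no maximal models, is Galois-stable, and has no long splitting chains. Any two limit models over a given $M\in\K_\mu$ are isomorphic over $M$.
\item Amalgamation fails in $\aleph_n$.
\item $\K$ has models of cardinality $\aleph_{n+1}$, and all of them are maximal. Hence $\K$ has no model of cardinality $\aleph_{n+2}$.
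\end{enumerate}
\end{theorem}

One might still hope that a categorical sentence whose models go well beyond $\aleph_\omega$ must have arbitrarily large models. By Morley's theorem \cite{Mo}, a model of cardinality $\beth_{\omega_1}$ is enough for any sentence of $\Lw$. Our second result says that categoricity in $\aleph_0,\dots,\aleph_n$ does not lower this bound at all.

\begin{theorem}[Hanf number]\label{hanf}
Let $1\leq n<\omega$ and $\beta<\omega_1$. There is a complete sentence of $\Lw$ which satisfies \textup{(1)} and \textup{(2)} of Theorem \ref{main}, has a model of cardinality $\beth_\beta$, and has no model of cardinality $\beth_{\omega_1}$.
\end{theorem}

The idea of both proofs is as follows. A model attaches some data to each finite set $w$ of points, and each $a\in w$ tests the part of the data that it can see. The sentence says that, when $w\setminus\{a\}$ is fixed, the test fails for only finitely many $a$. A large model then contains sets $w$ on which all the tests succeed, and this will be contradictory. In a small model we need to respect only a few of the tests on each $w$, and a few tests will carry no information.

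Section \ref{remarks} compares the results with earlier work and records the sources of the ideas.

\section{The Setting}\label{setting}

Fix $n\geq1$ and put $\ell=n+1$. The letters $u,v,w$ denote finite sets, and $t$ denotes a set with exactly $\ell$ elements. We write $v+a$ for $v\cup\{a\}$ when $a\notin v$, and $w-a$ for $w\setminus\{a\}$ when $a\in w$. Vocabularies are countable and may contain partial functions, which we identify with their graphs.

\begin{definition}\label{fibered}
A structure $A$ is \emph{fibered} over a set $I$ of \emph{points} if its universe is the disjoint union of $I$ and of \emph{fibers} $A_w$, one for each finite $w\subseteq I$ with $|w|>\ell$. For $X\subseteq I$, let $A\rest X$ be the structure induced on $X\cup\bigcup_{w\subseteq X}A_w$. We require:
\begin{enumerate}
\item $A_w$ has pairwise disjoint non-empty subsets $Y_{w,t}$, for $t\subseteq w$.
\item There is a predicate for $I$. There are relations tying each element of $A_w$ to the members of $w$, and each element of $Y_{w,t}$ to the members of $t$.
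\item Apart from the predicate for $I$, every tuple in a relation lies in some $A\rest w$ and meets $A_w$.
\end{enumerate}
If $A$ is fibered over a finite set $w$, its \emph{boundary} $\partial A$ is obtained by deleting the fiber over $w$, if there is one.
\end{definition}

By (3), a fiber-preserving bijection is an isomorphism as soon as it is one on each $A\rest w$.

\begin{definition}[States and views]
A \emph{position} is a pair $(u,t)$ with $t\subsetneq u\subseteq I$. A \emph{state} is a function $y$ on the positions with $y(u,t)\in Y_{u,t}$. For $a\in w$, the \emph{$a$-view of $y$ at $w$} is the restriction of $y$ to the positions $(u,t)$ such that
\[ u\subseteq w\quad\text{and}\quad a\in u\setminus t. \]
The positions with $u=w$ form its \emph{top part}, and the others form its \emph{lower part}.
\end{definition}

Our fibered structures will declare each possible $a$-view at $w$ to be \emph{accepted} or \emph{rejected}. A view is a finite tuple, so acceptance is recorded by one relation for each value of $|w|$. Its arguments are an arbitrary enumeration of $w$ starting with $a$, followed by the entries of the view. When $|w|\leq\ell$ the views are empty, and we regard them as accepted.

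A family of sets \emph{covers} $z$ if one of its members includes $z$. Here is all that we assume about the finite pieces of our models.

\begin{assumption}\label{pattern}
We are given a \emph{pattern}: a sequence $\langle P_k\mid k<\omega\rangle$ with the following properties.
\begin{enumerate}
\item $P_k$ is fibered over a set of $k$ points, and is generated by a finite set under its partial functions.
\item $P_k\rest u\cong P_{|u|}$ for every set $u$ of points of $P_k$.
\item\label{H} Let $A,A'$ be copies of $P_k$ over the same set $w$, with states $y,y'$. Let $f:\partial A\cong\partial A'$ be the identity on $w$, and let $\V$ be a family of at most $\ell$ proper subsets of $w$. Suppose that whenever $w-a\in\V$, the $a$-views of $y$ and $y'$ at $w$ are accepted and $f$ carries the lower part of the first to that of the second. Then $f$ extends to an isomorphism $A\cong A'$ which sends $y(w,t)$ to $y'(w,t)$ for every $t$ covered by $\V$.
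\end{enumerate}
\end{assumption}

\begin{remark}\label{attach}
Patterns will be built by induction on $k$. Given $P_j$ for $j<k$, call a structure a \emph{$k$-boundary} if it is as in Definition \ref{fibered} over a $k$-element set $w$, except that it has no fiber over $w$, and its restriction to each $u\subsetneq w$ is a copy of $P_{|u|}$. Any two $k$-boundaries over $w$ are isomorphic over $w$: apply (\ref{H}) with $\V=\emptyset$ to the proper subsets of $w$, in order of size. So once $P_k$ is defined, every $k$-boundary can be completed to a copy of $P_k$. We can therefore attach fibers over any set of points in order of size. In particular, $(k+1)$-boundaries exist.

One choice of $P_k$ is always available. Take a $k$-boundary and, if $k>\ell$, add a fiber consisting of one element for each $Y_{w,t}$, accepting all views. We then call level $k$ \emph{trivial}.
\end{remark}

\begin{definition}[Models]\label{model}
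A \emph{$t$-section} of a fibered structure is a function $r$ with $r(w)\in Y_{w,t}$ for all finite sets of points $w\supsetneq t$. A \emph{model} $N$ of the pattern consists of
\begin{enumerate}
\item a structure fibered over an infinite set $I=I^N$, with $N\rest w\cong P_{|w|}$ for all finite $w\subseteq I$, and
\item for each $t\subseteq I$, a set $R_t$ of new elements which name, without repetition, the members of one class of $t$-sections modulo finite difference.
\end{enumerate}
A \emph{selection} is a choice $\bar r=\langle r_t\in R_t\mid t\subseteq I\rangle$. It determines the state $y(w,t)=r_t(w)$. We require, for every selection and every finite $v\subseteq I$, that
\[
(*)\qquad F_{\bar r}(v):=\{a\in I\setminus v\mid\text{the $a$-view of $y$ at $v+a$ is rejected}\}\ \text{ is finite.}
\]
Let $\K$ be the class of models.
\end{definition}

We identify the members of $R_t$ with the sections they name. The vocabulary has relations tying them to $t$ and to their values. The notation $N\rest X$ refers to the points and fibers only.

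The set $F_{\bar r}(v)$ depends only on the finitely many $r_t$ with $t\subseteq v$. If these are changed at finitely many sets, then only the points $a$ in those sets are affected. So \emph{if $(*)$ holds for one selection, it holds for all}.

The condition $N\rest w\cong P_k$ says that some finite tuple with a prescribed diagram generates $N\rest w$. It follows that $\K$ is the class of models of a sentence of $\Lw$. The fibers are countable, so $\|N\|=|I^N|$.

\begin{definition}\label{strong}
For $M,N\in\K$, write $M\prec_{\K}N$ if $M$ is a substructure of $N$ and
\begin{enumerate}
\item[(a)] $M$ and $N$ have the same fibers over subsets of $I^M$;
\item[(b)] any two members of $R^M_t$ agree, in $N$, at every $w\not\subseteq I^M$;
\item[(c)] if $v\subseteq I^M$ and $a\in I^N\setminus I^M$, then every $a$-view at $v+a$ computed from sections in $M$ is accepted.
\end{enumerate}
\end{definition}

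Given a selection in $N$, say that $X\subseteq I^N$ \emph{supports} $b\in N$ if either $b\in N\rest X$, or $b\in R_t$ for some $t\subseteq X$ and $b$ agrees with $r_t$ at every $w\not\subseteq X$. Every element has a finite support. If $X$ is infinite and closed under $F_{\bar r}$, the elements supported by $X$ form a $\prec_{\K}$-submodel. Conversely, if $M\prec_{\K}N$ and $r_t\in M$ for all $t\subseteq I^M$, then $I^M$ is closed under $F_{\bar r}$ and $M$ is the set of elements supported by $I^M$.

Clauses (b) and (c) say that the finite sets in Definition \ref{model} do not grow in $\prec_{\K}$-extensions, so $\K$ is closed under unions of chains. The remaining axioms are immediate, and $\langle\K,\prec_{\K}\rangle$ is an AEC with $\LS(\K)=\aleph_0$. Corollary \ref{elementary} will identify $\prec_{\K}$ with $L_{\infty,\omega}$-elementary submodel.

\section{Covers}

To build an isomorphism we will apply Assumption \ref{pattern}(\ref{H}) at each finite set $w$, with a suitable family $\V(w)$. This section supplies the families. It is the only place where the smallness of a model is used. We say that $z$ is \emph{covered at $w$} if $\V(w)$ covers $z$. Since $\V(w)$ will consist of proper subsets of $w$, the set $w-a$ is covered at $w$ just when it belongs to $\V(w)$.

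\begin{lemma}[Existence of covers]\label{covers}
Let $m<\omega$ and $|I|\leq\aleph_m$. Let $F:[I]^{<\omega}\to[I]^{<\omega}$ with $F(\emptyset)=\emptyset$. Let $s\subseteq s^*\subseteq I$ be finite, with $F(v)\subseteq s^*$ for all $v\subseteq s$. Then we can assign to each non-empty finite $w\subseteq I$ a non-empty family $\V(w)$ of at most $m+1$ proper subsets of $w$ so that:
\begin{enumerate}
\item if $w-a\in\V(w)$, then $a\notin F(w-a)$, and $u-a\in\V(u)$ whenever $a\in u\subseteq w$;
\item each finite $z$ is covered at all but finitely many $w\supseteq z$;
\item $w\cap s$ is covered at $w$ whenever $w\not\subseteq s^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $m$. For $m=0$, write $I$ as the union of a weakly increasing sequence of finite sets
\[ I_{-1}=I_0=\emptyset,\quad I_1=s,\quad I_2=s^*,\quad I_3,\ \dots \]
such that $F(v)\subseteq I_{i+1}$ for $v\subseteq I_i$. Given $w$, let $h\geq1$ be least with $w\subseteq I_h$, and put $\V(w)=\{w\cap I_{h-2}\}$. Suppose $w\cap I_{h-2}=w-a$. Then $a\notin I_{h-1}$, while $F(w-a)\subseteq I_{h-1}$. Also, every $u$ with $a\in u\subseteq w$ has the same value of $h$. This proves (1). A set $z\subseteq I_i$ is covered at every $w\supseteq z$ with $w\not\subseteq I_{i+1}$, which proves (2) and (3).

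Now let $m>0$. Write $I$ as the union of a continuous, weakly increasing chain $\langle I_\alpha\mid\alpha<\omega_m\rangle$ of $F$-closed sets of cardinality at most $\aleph_{m-1}$, with $I_0=\emptyset$ and $s^*\subseteq I_1$. Say that $w$ has \emph{stage} $\alpha$ if $w\subseteq I_{\alpha+1}$ and $w\not\subseteq I_\alpha$. We define $\V$ by recursion on the stage, keeping (1) and (2) true within each $I_\alpha$.

At stage $\alpha$, for finite $v\subseteq I_{\alpha+1}$, let
\[
F_\alpha(v)=F(v)\cup\bigcup\{u\in[I_\alpha]^{<\omega}\mid u\neq\emptyset\text{ and $u\cap v$ is not covered at $u$}\}.
\]
This set is finite, by (2) within $I_\alpha$ applied to the subsets of $v$. Moreover $F_\alpha(\emptyset)=\emptyset$ and $F_0$ is a restriction of $F$. Apply the induction hypothesis to $I_{\alpha+1}$ and $F_\alpha$, using $s,s^*$ if $\alpha=0$ and empty sets otherwise. Call the resulting families $\V_\alpha(w)$. For $w$ of stage $\alpha$, put
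\[ \V(w)=\V_\alpha(w)\cup\{w\cap I_\alpha\}. \]

To check (1), let $w-a\in\V(w)$ and $a\in u\subseteq w$. If $w-a=w\cap I_\alpha$, then $a\notin I_\alpha\supseteq F(w-a)$, the set $u$ has stage $\alpha$, and $u-a=u\cap I_\alpha\in\V(u)$. Otherwise $w-a\in\V_\alpha(w)$, so $a\notin F_\alpha(w-a)\supseteq F(w-a)$. If $u$ has stage $\alpha$, then $u-a\in\V_\alpha(u)\subseteq\V(u)$. If $u\subseteq I_\alpha$, then $a\notin F_\alpha(w-a)$ forces $u\cap(w-a)=u-a$ to be covered at $u$, as required.

For (2), the empty set is always covered. A set $z$ of stage $\alpha$ is covered at all but finitely many supersets of stage $\alpha$, and at all supersets of later stage. Finally, (3) holds at stage $0$ by the choice of $\V_0$, and at later stages because $s\subseteq I_1$.
\end{proof}

\section{Categoricity and Uniqueness of Limit Models}

In this section the pattern is arbitrary. All of the structure theory comes from one lemma.

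\begin{lemma}[Extension of isomorphisms]\label{iso}
Let $N,N'\in\K$ have the same set $I$ of points. Fix selections $\bar r,\bar r'$ in them, with states $y,y'$, and put $F(v)=F_{\bar r}(v)\cup F_{\bar r'}(v)$. Let $X\subseteq I$ be closed under $F$. Let $s\subseteq s^*\subseteq I$ be finite, with $F(v)\subseteq s^*$ for all $v\subseteq s$. Let
\[ f_0:(N\rest X)\cup(N\rest s^*)\cong(N'\rest X)\cup(N'\rest s^*) \]
be the identity on points and carry $y$ to $y'$. Suppose that either $|I|\leq\aleph_{n-1}$, or $|I|\leq\aleph_n$ and $X=\emptyset$.

Then $f_0$ extends to an isomorphism $f:N\cong N'$ which is the identity on $I$ and satisfies $f(r_t)=r'_t$ whenever $t\subseteq X$ or $t\subseteq s$.
\end{lemma}

\begin{proof}
Take $\V$ from Lemma \ref{covers}, with $m=n$ if $X=\emptyset$ and $m=n-1$ otherwise. Call $w$ \emph{old} if $w\subseteq X$ or $w\subseteq s^*$. For all other $w$, put $\V^+(w)=\V(w)$ if $X=\emptyset$, and $\V^+(w)=\V(w)\cup\{w\cap X\}$ if $X\neq\emptyset$. In both cases $\V^+(w)$ consists of at most $n+1=\ell$ proper subsets of $w$.

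By induction on $|w|$ we define $f$ on the fiber over $w$, so that it is an isomorphism $N\rest w\cong N'\rest w$. On old sets we use $f_0$. On the others we arrange that
\[
(**)\qquad f(y(w,t))=y'(w,t)\quad\text{whenever $\V^+(w)$ covers $t$.}
\]
Assumption \ref{pattern}(\ref{H}) does this, once we check its hypothesis. So let $w-a\in\V^+(w)$. Then $a\notin F(w-a)$, either by Lemma \ref{covers}(1) or because $w-a=w\cap X$ and $X$ is closed. Hence both $a$-views at $w$ are accepted. Let $(u,t)$ be a position in their lower part. If $u$ is old, then $f_0$ sends $y(u,t)$ to $y'(u,t)$. If not, then $u-a\in\V^+(u)$, either by Lemma \ref{covers}(1) or because $u-a=u\cap X$. As $t\subseteq u-a$, we can apply $(**)$ at $u$. This completes the induction.

By $(**)$ and Lemma \ref{covers}(2), the section $f\circ r_t$ differs from $r'_t$ at only finitely many sets. So composition with $f$ maps $R^N_t$ onto $R^{N'}_t$, and $f$ extends to an isomorphism of the models. If $t\subseteq X$ or $t\subseteq s$, then $\V^+(w)$ covers $t$ for every $w\supsetneq t$ that is not old. In that case $f\circ r_t=r'_t$.
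\end{proof}

Taking $X=s=s^*=\emptyset$ gives the first conclusion.

\begin{theorem}[Categoricity]\label{categoricity}
If $N,N'\in\K$ have cardinality at most $\aleph_n$, then every bijection $I^N\to I^{N'}$ extends to an isomorphism $N\cong N'$. In particular, if $\K\neq\emptyset$ then the sentence defining $\K$ is complete.
\end{theorem}

\begin{corollary}\label{elementary}
For $M,N\in\K$, we have $M\prec_{\K}N$ if and only if $M$ is an $L_{\infty,\omega}$-elementary submodel of $N$.
\end{corollary}

\begin{proof}
In an $L_{\infty,\omega}$-elementary extension, a tuple generating $M\rest w$ still generates $N\rest w$, and finite definable sets do not grow. This gives (a), (b) and (c).

Conversely, suppose first that $M\prec_{\K}N$ are countable, and let $\bar b\in M$ be a finite tuple. Choose a selection $\bar r$ in $M$ and extend it to one in $N$. Let $s\subseteq I^M$ be a finite support of $\bar b$, and put $s^*=s\cup\bigcup_{v\subseteq s}F_{\bar r}(v)$. By (c), this set is the same in $M$ and in $N$. Identify $I^M$ with $I^N$ by a bijection fixing $s^*$, and apply Lemma \ref{iso} with $X=\emptyset$ and $f_0$ the identity. We obtain an isomorphism $M\cong N$ fixing $\bar b$. Hence the inclusion is $L_{\infty,\omega}$-elementary. The general case follows, since every model is the directed union of its countable $\prec_{\K}$-submodels.
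\end{proof}

\begin{theorem}[Superstability and limit models]\label{superstable}
Suppose that $\K$ has a model of cardinality $\aleph_n$. Let $\aleph_0\leq\mu<\aleph_n$ and $M\in\K_\mu$.
\begin{enumerate}
\item If $N,N'\in\K_\mu$ extend $M$, then every bijection $I^N\to I^{N'}$ fixing $I^M$ extends to an isomorphism over $M$.
\item $M$ has an extension in $\K_\mu$ with $\mu$ new points, and every such extension is universal over $M$.
\item $\K$ has disjoint amalgamation in $\mu$ and is Galois-stable in $\mu$. Any two limit models over $M$ are isomorphic over $M$.
\item For each Galois type $p$ over $M$ there is a finite $C\subseteq M$ such that $p$ does not $\mu$-split over any $M_0\prec_{\K}M$ containing $C$. In particular, $\K$ has no long splitting chains in $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Identify the points by the bijection, and choose selections with $r_t=r'_t\in M$ for $t\subseteq I^M$. Apply Lemma \ref{iso} with $X=I^M$, $s=s^*=\emptyset$ and $f_0$ the identity. The isomorphism fixes $M\rest X$ and each $r_t$ with $t\subseteq X$. So it fixes every element supported by $X$, that is, all of $M$.

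(2) There is a model of cardinality $\mu^+$ and $\K$ is categorical in $\mu$, so no member of $\K_\mu$ is maximal. A proper extension has a new point. Hence a chain of length $\mu$ yields an extension with $\mu$ new points. In the same way, any extension of $M$ in $\K_\mu$ can be enlarged to one with $\mu$ points outside $M$. Universality now follows from (1).

(3) Let $N_1,N_2\in\K_\mu$ extend $M$. Extend $N_i$ to $N_i^*\in\K_\mu$ by adding $\mu$ new points. By (1) there is $f:N_1^*\cong N_2^*$ over $M$ which sends $I^{N_1}\setminus I^M$ outside $I^{N_2}$. The points and fibers common to $f[N_1]$ and $N_2$ lie in $M$. A common section belongs to $R_t$ for some $t\subseteq I^M$, and by (b) it differs from a member of $R_t^M$ only at subsets of $I^M$. So $f[N_1]\cap N_2=M$.

A universal extension of $M$ realizes every type over $M$, which gives stability. A limit model over $M$ is universal over $M$, so it has $\mu$ new points. Uniqueness follows from (1).

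(4) Let $p$ be realized by $b\in N$, where $N\in\K_\mu$ has $\mu$ points outside $M$. Choose a selection $\bar r$ in $N$ with $r_t\in M$ for $t\subseteq I^M$. Let $s$ be a finite support of $b$, and put $s^*=s\cup\bigcup_{v\subseteq s}F_{\bar r}(v)$. Let $C$ consist of $s^*\cap I^M$ and the $r_t$ with $t\subseteq s^*\cap I^M$.

Suppose $C\subseteq M_0\prec_{\K}N_1,N_2\prec_{\K}M$ and $h:N_1\cong N_2$ is over $M_0$. Put $X=I^{N_1}$. There is a permutation $\pi$ of $I^N$ which agrees with $h$ on $X$ and fixes $s^*$ pointwise. Choose two selections $\bar q,\bar q'$ in $N$ such that
\[
q_t=q'_t=r_t\ \text{ for }t\subseteq s^*,\qquad q_t\in N_1\text{ and }q'_{\pi[t]}=h(q_t)\ \text{ for }t\subseteq X.
\]
These demands are compatible by the choice of $C$. Identify the points of $(N,\bar q)$ with those of $(N,\bar q')$ by $\pi$. Then $X$ is closed as in Lemma \ref{iso}, because $N_1,N_2\prec_{\K}N$. Apply that lemma with $f_0$ equal to $h$ on $N\rest X$ and to the identity on $N\rest s^*$. We get an automorphism of $N$ which extends $h$ and fixes $b$. Therefore $h(p\rest N_1)=p\rest N_2$.
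\end{proof}

So clauses (1) and (2) of the Main Theorem hold for every pattern which has a model of cardinality $\aleph_n$. It remains to find patterns which bound the size of their models.

\section{Maximal Models}

The bound in the Main Theorem comes from Kuratowski's characterization of the cardinals $\aleph_m$.

\begin{fact}[Free sets, \cite{Ku}]\label{kuratowski}
Suppose $|I|\geq\aleph_m$ and $F$ assigns a finite set to each $m$-element subset of $I$. Then there is $u\subseteq I$ with $|u|=m+1$ which is \emph{free}, that is, $a\notin F(u-a)$ for all $a\in u$.
\end{fact}

\begin{definition}[The parity pattern]
Every level except $\ell+2$ is trivial. Let $|w|=\ell+2$. The sets $t\subseteq w$ are the complements of the edges $e$ of the complete graph on $w$. The fiber over $w$ consists of a copy $Y_{w,w\setminus e}$ of the two-element field $\FF$ for each edge $e$. The top part of an $a$-view is then a tuple $\langle z_e\mid a\in e\rangle$, and there is only one possible lower part. Fix $\chi:w\to\FF$ with $\sum_{a\in w}\chi(a)=1$, and accept the view if and only if
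\[ \sum_{e\ni a}z_e=\chi(a). \]
Only acceptance and the relations of Definition \ref{fibered} belong to the structure. The identifications with $\FF$ and the function $\chi$ do not.
\end{definition}

If we add the equations for all $a\in w$, each edge is counted twice and we obtain $0=1$. Therefore:
\[
(\dagger)\qquad\text{if $|w|=\ell+2$, no state has all its views at $w$ accepted.}
\]

\begin{lemma}
The parity pattern satisfies Assumption \ref{pattern}.
\end{lemma}

\begin{proof}
Each $P_k$ is finite, so only clause (\ref{H}) at level $\ell+2$ needs proof. For an $\FF$-valued function $z$ on the edges, write $dz(a)=\sum_{e\ni a}z_e$. Translating the coordinates by $z$ replaces $\chi$ by $\chi+dz$, which again has sum $1$. So we may choose coordinates in $A$ and $A'$ in which $y$ and $y'$ vanish at $w$. Acceptance is then given by functions $\chi,\chi'$ of sum $1$.

Let $J=\{a\mid w-a\in\V\}$ and $j=|J|$. By hypothesis, $\chi$ and $\chi'$ vanish on $J$. The set $w\setminus e$ is covered by $\V$ just when $e$ meets $J$ or $w\setminus e\in\V$. Delete the vertices in $J$ and all these edges. What remains is a complete graph on $\ell+2-j$ vertices with at most $\ell-j$ edges removed. It is connected, since each cut of that complete graph has at least $\ell+1-j$ edges.

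The support of $\chi+\chi'$ consists of an even number of remaining vertices. Join them in pairs by paths in the remaining graph, and let $z$ be the sum of these paths. Then $dz=\chi+\chi'$, and $z_e=0$ whenever $w\setminus e$ is covered. Translation by $z$ is the required extension of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\K$ be the class of models of the parity pattern. To construct models, we choose a point $\rho(w)\in w$ in each $(\ell+2)$-element set $w$, and attach the fiber over $w$ with $\chi$ the indicator function of $\rho(w)$. The zero state then has exactly one rejected view at $w$, namely the $\rho(w)$-view. Let $R_t$ be the class of the zero section. We obtain a model provided that for each $v$ only finitely many $a$ satisfy $\rho(v+a)=a$.

\begin{claim}
$\K$ has a model of cardinality $\aleph_{n+1}$.
\end{claim}

\begin{proof}
Let $|I|=\aleph_{n+1}=\aleph_\ell$, and apply Lemma \ref{covers} with $F$ constantly empty. Each $\V(w)$ has at most $\ell+1$ members. So for $|w|=\ell+2$ we can choose $\rho(w)$ with $w-\rho(w)\notin\V(w)$. If $\rho(v+a)=a$, then $v$ is not covered at $v+a$. By Lemma \ref{covers}(2), this happens for only finitely many $a$.
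\end{proof}

Clauses (1) and (2) now follow from Theorems \ref{categoricity} and \ref{superstable}.

\begin{claim}
Every $M\in\K_{\aleph_{n+1}}$ is maximal.
\end{claim}

\begin{proof}
Otherwise there are $N\succ_{\K}M$ and $a\in I^N\setminus I^M$. Choose a selection $\bar r$ in $N$ with $r_t\in M$ for $t\subseteq I^M$. Apply Fact \ref{kuratowski}, with $m=\ell$, to the map $v\mapsto F_{\bar r}(v+a)$ on $[I^M]^\ell$. We get a free set $u\subseteq I^M$ with $\ell+1$ elements. At $u+a$, the views of the members of $u$ are accepted by freeness, and the $a$-view is accepted by Definition \ref{strong}(c). This contradicts $(\dagger)$.
\end{proof}

Since $\LS(\K)=\aleph_0$, there is no model of cardinality $\aleph_{n+2}$. This proves (4).

\begin{claim}
Amalgamation fails in $\aleph_n$.
\end{claim}

\begin{proof}
Let $M\in\K_{\aleph_n}$, with a fixed selection. We first explain how to add finitely many points to $M$. Apply Lemma \ref{covers} to $I^M$, with $F$ constantly empty, to get families of at most $\ell$ sets. If an $(\ell+2)$-element set $w=u+a$ has exactly one new point $a$, choose $\rho(w)\in u$ with $u-\rho(w)\notin\V(u)$. If $w$ has several new points, let $\rho(w)$ be any of them. Attach the new fibers as above, and extend the selection, and all sections of $M$, by zero. Condition $(*)$ holds by Lemma \ref{covers}(2), since there are only finitely many new points. The result is a $\prec_{\K}$-extension of $M$, because $\rho(w)$ is never the only new point of $w$.

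Let $N_1$ be such an extension with one new point $c$. Split $I^M$ into sets $X_a,X_b$ of cardinality $\aleph_n$. Let $N_2$ be such an extension with two new points $a,b$, where
\[
\rho(t+a+b)=a\ \text{ for }t\subseteq X_a,\qquad\rho(t+a+b)=b\ \text{ for }t\subseteq X_b.
\]
Let $\bar r$ be the selection used to build $N_2$. Suppose that $N_1$ and $N_2$ can be amalgamated over $M$. We may then assume $N_1,N_2\prec_{\K}N$.

Suppose first that $c\notin\{a,b\}$. Choose a selection $\bar q$ in $N$ which uses sections of $M$, of $N_1$ and of $N_2$ on subsets of their respective sets of points. By Fact \ref{kuratowski}, the map $v\mapsto F_{\bar q}(v+a+c)$ on $[I^M]^n$ has a free set $t$. At $t+a+c$ the views of the members of $t$ are accepted. The $a$-view is accepted because $a\notin N_1$, and the $c$-view because $c\notin N_2$. This contradicts $(\dagger)$.

By symmetry, we may therefore suppose that $c=a$. For each $v\in[X_b]^n$ choose $q_{v+a}\in R^{N_1}_{v+a}$. In $N$ it differs from $r_{v+a}$ at finitely many sets. Let $F(v)$ be the union of those sets, take $t\subseteq X_b$ free for $F$, and put $w=t+a+b$. By freeness, $q_{v+a}(w)=r_{v+a}(w)$ for all $v\in[t]^n$. Also $r_t\in M$. So the $b$-view of the state of $\bar r$ at $w$ can be computed from sections in $N_1$. It is accepted, since $b\notin N_1$. But $\rho(w)=b$, a contradiction.
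\end{proof}

With Corollary \ref{elementary}, this finishes the proof of the Main Theorem.
\end{proof}

\section{The Hanf Number}

In the parity pattern the tests can never all succeed. For Theorem \ref{hanf} we let them all succeed only when a certain coloring is correct. We start with the coloring.

Fix $\beta<\omega_1$. We may increase it, so assume $\beta\geq\omega$. Let $\alpha=\omega+\beta$, so that $|V_\alpha|=\beth_\beta$, and fix a linear order of $V_\alpha$. Choose a binary operation $\delta$ on $V_\alpha$ such that $\delta(x,x')$ lies in the symmetric difference of $x$ and $x'$ whenever $x\neq x'$. List all terms in $\delta$ and the variables $x_0,x_1,\dots$ as $\langle\tau_j\mid2\ell<j<\omega\rangle$, in such a way that $\tau_j$ uses only variables among $x_0,\dots,x_{j-1}$. For $j>2\ell$ and $a_0<\dots<a_{j-1}$ in $V_\alpha$, put
\[ c(\{a_0,\dots,a_{j-1}\})=\operatorname{rank}\tau_j(a_0,\dots,a_{j-1}). \]
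The \emph{colors} are thus the ordinals below $\alpha$.

Given any coloring, say that a set $w$ is \emph{homogeneous with trace} $\langle\eta_j\mid2\ell<j<|w|\rangle$ if, for each such $j$, all $j$-element subsets of $w$ have color $\eta_j$. Let $W$ be the set of traces of the finite $c$-homogeneous subsets of $V_\alpha$. It contains the empty trace.

\begin{lemma}\label{wellfounded}
No infinite sequence $\langle\eta_j\mid2\ell<j<\omega\rangle$ has all its finite initial segments in $W$.
\end{lemma}

\begin{proof}
Suppose there is one. Take the first order theory of $(V_\alpha,\in,\delta)$, expanded by a predicate for each rank. Add distinct constants $a_\xi$ for $\xi<|V_\alpha|^+$, and axioms saying that $\tau_j(a_{\xi_0},\dots,a_{\xi_{j-1}})$ has rank $\eta_j$ whenever $\xi_0<\dots<\xi_{j-1}$. Every finite part of this theory is satisfied using a large enough finite homogeneous set. So the theory has a model.

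Consider the substructure generated by the constants. Each of its elements satisfies a rank predicate, so its membership relation is well-founded, with ranks below $\alpha$. It is extensional because it is closed under $\delta$. By the Mostowski collapse it embeds into $V_\alpha$, which is too small.
\end{proof}

We now define the pattern. Levels $k\leq2\ell$ are trivial. For $|u|>2\ell$, the fiber over $u$ will carry a coloring $g$ of $\prod_{t\subseteq u}Y_{u,t}$, recorded by one relation for each color. A state $y$ thereby gives $u$ the color $g(\langle y(u,t)\mid t\subseteq u\rangle)$.

Let $k>2\ell$, suppose the lower levels are defined, and let $B$ be a $k$-boundary over a set $w$. It is finitely generated, so $B$ and $\Aut(B)$ are countable. For $a\in w$, let $L_a$ be the countable set of all possible lower parts of $a$-views at $w$. Call $\langle z_a\in L_a\mid a\in w\rangle$ \emph{forbidden} if the $z_a$ all come from one state on $B$, and the colors given by that state make $w$ homogeneous with a trace outside $W$.

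Let $\mathcal C$ be the class of finite structures consisting of disjoint sets $Y_t$ for $t\subseteq w$, a function $g:\prod_tY_t\to\alpha$, and partial functions
\[ \lambda_a:\prod_{t\subseteq w-a}Y_t\to L_a\qquad(a\in w), \]
subject to one restriction: there is no $\bar y\in\prod_tY_t$ for which all the values $\lambda_a(\langle y_t\mid t\subseteq w-a\rangle)$ are defined and form a forbidden tuple. We regard these as relational structures, with one relation for each value of each function.

\begin{lemma}\label{fraisse}
$\mathcal C$ is a Fra\"\i ss\'e class.
\end{lemma}

\begin{proof}
It is closed under substructures and has countably many isomorphism types. Let $Z_1,Z_2\in\mathcal C$ meet in a common, possibly empty, substructure. Form their union. On tuples lying in neither $Z_i$, let $g$ be $0$ and leave the $\lambda_a$ undefined. If $\bar y\in\prod_tY_t$ lies in neither $Z_i$, there are $t,t'$ with $y_t\notin Z_1$ and $y_{t'}\notin Z_2$. As $k>2\ell$, there is $a\in w\setminus(t\cup t')$, and $\lambda_a$ is undefined on the corresponding part of $\bar y$. So the union is in $\mathcal C$.
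\end{proof}

Let $Z$ be the Fra\"\i ss\'e limit of $\mathcal C$. Attach it to $B$ as the fiber over $w$, with $Y_{w,t}=Y_t$ and with the coloring $g$. Accept an $a$-view at $w$ just when $\lambda_a$ sends its top part to its lower part. The $\lambda_a$ are now recorded only through acceptance. Call the resulting structure $Q$.

Say that $(\sigma,p)$ is a \emph{compatible pair} if $\sigma\in\Aut(B)$, $p$ is a finite partial injection of $Z$ into itself, and $\sigma\cup p$ is a partial isomorphism of $Q$. Each $\sigma$ preserves the set of forbidden tuples, so relabelling $Z$ along $\sigma$ gives another Fra\"\i ss\'e limit of $\mathcal C$. By uniqueness and homogeneity of the limit, every compatible pair extends to an automorphism of $Q$.

It remains to make $Q$ finitely generated. There are only countably many compatible pairs, so some countable group $G\leq\Aut(Q)$ contains an extension of each. Obtain $P_k$ from $Q$ by adding a copy of the set $G$ to the fiber over $w$, together with the following functions on $G$:
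\[ \gamma\mapsto\gamma(x)\quad(x\in Q),\qquad\gamma\mapsto\gamma\gamma'\quad(\gamma'\in G). \]
Then $P_k$ is generated by the identity element of $G$. Each member of $G$ extends to an automorphism of $P_k$, acting on the new elements by left multiplication.

\begin{lemma}
$P_k$ satisfies Assumption \ref{pattern}.
\end{lemma}

\begin{proof}
Only clause (\ref{H}) remains. Let $p$ send $y(w,t)$ to $y'(w,t)$ for each $t$ covered by $\V$. It is enough to show that $f\cup p$ is a partial isomorphism. For then, after $A$ and $A'$ are identified with $P_k$, it is a compatible pair and extends to a member of $G$.

Suppose $w-a\notin\V$. For each $v\in\V$ choose a point of $w\setminus v$ other than $a$. There are at most $\ell$ such points, so they lie in some $t\subseteq w-a$, and this $t$ is not covered. Thus neither the domain nor the range of $p$ contains the top part of an $a$-view. Since $k>\ell$, there is at least one such $a$, so they contain no argument of $g$ either.

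Suppose $w-a\in\V$. Then the domain and the range of $p$ each contain the top part of exactly one accepted $a$-view, since $\lambda_a$ is a function. These are the views of $y$ and $y'$, and by hypothesis $f\cup p$ sends one to the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hanf}]
Let $\K$ be the class of models of this pattern.

\begin{claim}
$\K$ has a model of cardinality $\beth_\beta$.
\end{claim}

\begin{proof}
Let $I=V_\alpha$. Attach fibers in order of size, and at the same time choose a state $y$ all of whose views are accepted and which gives each $w$ with $|w|>2\ell$ the color $c(w)$. At such a set $w$, the lower parts of the views of $y$ have already been chosen. They do not form a forbidden tuple, by the definition of $W$. So $\mathcal C$ contains the structure with one element in each $Y_t$, with color $c(w)$, and with these lower parts as the values of the $\lambda_a$. This structure embeds in the Fra\"\i ss\'e limit, and we use its image for the values $y(w,t)$.

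Let $R_t$ be the class of the section $w\mapsto y(w,t)$. Condition $(*)$ holds for this selection, and hence for all.
\end{proof}

As $\beth_\beta>\aleph_n$, Theorems \ref{categoricity} and \ref{superstable} apply.

\begin{claim}
$\K$ has no model of cardinality $\beth_{\omega_1}$.
\end{claim}

\begin{proof}
Suppose that $N$ is one. Fix a selection, with state $y$, and well-order $I^N$. For $w=\{a_0<\dots<a_{j-1}\}$ with $j>2\ell$, let $e(w)$ be the pair consisting of the color that $y$ gives to $w$ and the set
\[ \{i<j\mid\text{the $a_i$-view of $y$ at $w$ is rejected}\}. \]
The function $e$ has countably many values.

By induction on $j>2\ell$ we choose pairs $(\eta_j,S_j)$ with the following property. For every $\gamma<\omega_1$ there is a set of at least $\beth_\gamma$ points on whose $i$-element subsets $e$ has the constant value $(\eta_i,S_i)$, for all $i$ with $2\ell<i\leq j$. To choose the next pair, apply the Erd\H os--Rado theorem to a set of at least $\beth_{\gamma+\omega}$ points from the previous step, or to $I^N$ at the first step. This gives a suitable value for each $\gamma$, and one value occurs for unboundedly many $\gamma<\omega_1$.

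Each $S_j$ is empty. For suppose $i\in S_j$, and take an uncountable set as above. In it we can fix $j-1$ points, forming a set $v$, so that infinitely many points $a$ occupy place $i$ in $v+a$. All these $a$ belong to $F_{\bar r}(v)$, contrary to $(*)$.

So for each $k>2\ell$ there is a $k$-element set $w$ at which all views of $y$ are accepted, and which is homogeneous with trace $\langle\eta_j\mid2\ell<j<k\rangle$. The lower parts of these views do not form a forbidden tuple, by the restriction defining $\mathcal C$. Hence the trace is in $W$. This contradicts Lemma \ref{wellfounded}.
\end{proof}

This proves Theorem \ref{hanf}.
\end{proof}

\section{Concluding remarks}\label{remarks}

Earlier examples related to Question \ref{question} either have arbitrarily large models or are not known, in ZFC, to be uncountably categorical. We describe the closest ones.

Hart and Shelah \cite{HaSh} found sentences whose categoricity stops at a prescribed $\aleph_n$. Baldwin and Kolesnikov \cite{BaKo} determined their categoricity and tameness and proved disjoint amalgamation, and Boney and Vasey \cite{BoVa} studied their good frames. From these examples we take the device of naming a function only up to finitely many changes, and the idea of proving categoricity by an induction which trades cardinality for dimension. What we add is condition $(*)$, together with tests which cannot be jointly satisfied although any $\ell$ of them reveal nothing. This turns an obstruction to uniqueness into an obstruction to existence.

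Complete sentences whose largest models have cardinality $\aleph_1$, or $\aleph_\alpha$ for a countable $\alpha$, are due to Knight \cite{Kn} and Hjorth \cite{Hj}. The use of free sets to bound the size of models appears in Laskowski and Shelah \cite{LaSh} and in Baldwin, Koerwien and Laskowski \cite{BKL}. The latter paper gives complete sentences for which amalgamation holds in some cardinals and fails in others. As far as we know, none of these sentences is $\aleph_1$-categorical.

Shelah \cite{Sh88} gave a class defined with the quantifier ``there exist uncountably many'' which has no model above the continuum and is $\aleph_1$-categorical under $\mathrm{MA}_{\aleph_1}$; see also \cite{Ba}. It fails amalgamation in $\aleph_0$, and it has $2^{\aleph_1}$ models of cardinality $\aleph_1$ if $2^{\aleph_0}<2^{\aleph_1}$.

Malitz, under GCH, and Baumgartner, in ZFC, showed that the Hanf number of complete sentences is $\beth_{\omega_1}$ (see \cite{Bau}). Theorem \ref{hanf} strengthens this to sentences categorical up to any $\aleph_n$. The ranks and the iterated partition argument in its proof follow Morley \cite{Mo}, and classes defined by restricting the colors of homogeneous sets were studied by Kolesnikov and Lambie-Hanson \cite{KoLH}. The word \emph{view} and the shape of Assumption \ref{pattern}(\ref{H}) are borrowed from the zero-knowledge proofs of Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS}, in which all views together certify a statement while a few disclose nothing.

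The consequences for the local theory can be summarized as follows.
\begin{enumerate}
\item Both existence statements of Fact \ref{shelah} for finitely many cardinals are optimal, and no hypothesis on cardinal arithmetic improves them. If $2^{\aleph_0}>\aleph_2$, an $\aleph_1$-categorical sentence of $\Lw$ need not even have a model of cardinality $2^{\aleph_0}$.
\item For each $\mu<\aleph_\omega$, a class may be categorical in $\mu$ and $\mu^+$, and have disjoint amalgamation, stability, no long splitting chains and unique limit models in $\mu$, while it fails amalgamation in $\mu^+$ and has no model in $\mu^{+3}$. So the monster model assumed in \cite{GVV} cannot be recovered from these properties, and the cardinal $\mu^{++}$ in the existence theorem of \cite{MVY} cannot be raised.
\end{enumerate}

Our examples have countable L\"owenheim--Skolem number, and we have not proved the analogue of (2) for $\mu\geq\aleph_\omega$. We also have not computed the exact point, between $\beth_\beta$ and $\beth_{\omega_1}$, at which the models in Theorem \ref{hanf} stop.

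\begin{thebibliography}{KoLH}

\bibitem[Ba]{Ba} Baldwin, John T. {\bf Categoricity}. University Lecture Series 50. American Mathematical Society (2009).

\bibitem[BKL]{BKL} Baldwin, John T., Martin Koerwien and Michael C. Laskowski. ``Disjoint amalgamation in locally finite AEC.'' \emph{Journal of Symbolic Logic} {\bf 82} (2017): 98--119.

\bibitem[BaKo]{BaKo} Baldwin, John T. and Alexei Kolesnikov. ``Categoricity, amalgamation, and tameness.'' \emph{Israel Journal of Mathematics} {\bf 170} (2009): 411--443.

\bibitem[Bau]{Bau} Baumgartner, James E. ``The Hanf number for complete $\Lw$-sentences (without GCH).'' \emph{Journal of Symbolic Logic} {\bf 39} (1974): 575--578.

\bibitem[BoVa]{BoVa} Boney, Will and Sebastien Vasey. ``Good frames in the Hart--Shelah example.'' arXiv:1607.03885.

\bibitem[GVV]{GVV} Grossberg, Rami, Monica VanDieren and Andr\'es Villaveces. ``Uniqueness of limit models in classes with amalgamation.'' \emph{Mathematical Logic Quarterly} {\bf 62} (2016): 367--382.

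\bibitem[HaSh]{HaSh} Hart, Bradd and Saharon Shelah. ``Categoricity over $P$ for first order $T$ or categoricity for $\varphi\in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0,\dots,\aleph_{k-1}$.'' \emph{Israel Journal of Mathematics} {\bf 70} (1990): 219--235.

\bibitem[Hj]{Hj} Hjorth, Greg. ``Knight's model, its automorphism group, and characterizing the uncountable cardinals.'' \emph{Journal of Mathematical Logic} {\bf 2} (2002): 113--144.

\bibitem[IKOS]{IKOS} Ishai, Yuval, Eyal Kushilevitz, Rafail Ostrovsky and Amit Sahai. ``Zero-knowledge from secure multiparty computation.'' \emph{Proceedings of the 39th ACM Symposium on Theory of Computing} (2007): 21--30.

\bibitem[Kn]{Kn} Knight, Julia F. ``A complete $L_{\omega_1\omega}$-sentence characterizing $\aleph_1$.'' \emph{Journal of Symbolic Logic} {\bf 42} (1977): 59--62.

\bibitem[KoLH]{KoLH} Kolesnikov, Alexei and Chris Lambie-Hanson. ``The Hanf number for amalgamation of coloring classes.'' \emph{Journal of Symbolic Logic} {\bf 81} (2016): 570--583.

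\bibitem[Ku]{Ku} Kuratowski, Casimir. ``Sur une caract\'erisation des alephs.'' \emph{Fundamenta Mathematicae} {\bf 38} (1951): 14--17.

\bibitem[LaSh]{LaSh} Laskowski, Michael C. and Saharon Shelah. ``On the existence of atomic models.'' \emph{Journal of Symbolic Logic} {\bf 58} (1993): 1189--1194.

\bibitem[MVY]{MVY} Mazari-Armida, Marcos, Sebastien Vasey and Wentao Yang. ``On stability and existence of models in abstract elementary classes.'' arXiv:2406.15263.

\bibitem[Mo]{Mo} Morley, Michael. ``Omitting classes of elements.'' In {\bf The Theory of Models}. North-Holland (1965): 265--273.

\bibitem[Sh 48]{Sh48} Shelah, Saharon. ``Categoricity in $\aleph_1$ of sentences in $L_{\omega_1,\omega}(Q)$.'' \emph{Israel Journal of Mathematics} {\bf 20} (1975): 127--148.

\bibitem[Sh 87]{Sh87} ---. ``Classification theory for nonelementary classes, I. The number of uncountable models of $\psi\in L_{\omega_1,\omega}$.'' Parts A and B. \emph{Israel Journal of Mathematics} {\bf 46} (1983): 212--240 and 241--273.

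\bibitem[Sh 88]{Sh88} ---. ``Classification of nonelementary classes, II. Abstract elementary classes.'' In {\bf Classification Theory}. Lecture Notes in Mathematics 1292. Springer (1987): 419--497.

\bibitem[Sh i]{Shi} ---. {\bf Classification Theory for Abstract Elementary Classes}. College Publications (2009).

\end{thebibliography}
\end{document}
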